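\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\def\pa{\partial}
\def\R{\mathbb R}
\def\A{\mathscr A}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cQ{\mathcal Q}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\fq{\mathfrak q}
\def\fB{\mathfrak B}
\def\ve{\varepsilon}

\title{Nonlinear stability of all self-similar Goldreich--Weber stars\\ and the threshold between escape and recollapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Building on the observation of Had\v zi\'c and Jang that the expansion of a gas acts as a friction in comoving variables, we study the mass-critical Euler--Poisson system near the Goldreich--Weber stars that expand at the self-similar rate $t^{2/3}$. We prove that every such star with a physical vacuum boundary is asymptotically stable, modulo Galilean transformations, under small perturbations with the same mass and energy. The perturbations need no symmetry and may carry vorticity. Stability was previously known only for irrotational perturbations of profiles close to the Lane--Emden star. We also show that zero energy is a threshold: nearby stars of positive energy exist globally and expand linearly, while those of negative energy reach a maximal size and then contract.
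\end{abstract}

\section{Introduction}

A self-gravitating ideal gas surrounded by vacuum is described by its density $\rho$, its velocity ${\bf u}$, and the region $\Omega(t)\subset\R^3$ that it occupies. These solve the free boundary Euler--Poisson system
\begin{subequations}\label{E:EP}
\begin{alignat}{2}
\pa_t\rho+\dv(\rho{\bf u})&=0&&\quad\text{in }\Omega(t),\\
\rho(\pa_t{\bf u}+{\bf u}\cdot\nabla{\bf u})+\nabla p+\rho\nabla\Phi&=0&&\quad\text{in }\Omega(t),\\
\Delta\Phi=\rho,\qquad \lim_{|y|\to\infty}\Phi&=0&&\quad\text{in }\R^3,\\
p&=0&&\quad\text{on }\pa\Omega(t),
\end{alignat}
\end{subequations}
and the boundary moves with the fluid. We take
\[
p=\tfrac14\rho^{4/3},
\]
where the numerical constants are a choice of units. The exponent $\frac43$ models radiation-dominated stars and degenerate stellar cores. It is the only exponent for which pressure and gravity scale alike under mass-preserving dilations. We impose the \emph{physical vacuum condition}: the enthalpy $\rho^{1/3}$ vanishes on the boundary with a finite, nonzero normal derivative.

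Goldreich and Weber \cite{GW} found a family of homologous solutions; see also \cite{Ma,FL}. Let $\Omega=B_R(0)$ and $\mu>0$. We call a radial function $w\in C^\infty(\overline\Omega)$ a \emph{GW profile} if
\begin{equation}\label{E:PROFILE}
\Delta w+w^3=3\mu,\qquad w>0\ \text{ in }\Omega,\qquad w(R)=0,\qquad w'(R)<0.
\end{equation}
With the normalization $w(0)=1$, these profiles form a branch that starts from the Lane--Emden star at $\mu=0$. Numerically it ends at $3\mu\approx0.00654$, where $w'(R)$ vanishes \cite{GW}. Each profile generates the solutions
\begin{equation}\label{E:GW}
\rho(t,y)=\lambda^{-3}w^3(y/\lambda),\qquad {\bf u}(t,y)=\frac{\dot\lambda}{\lambda}y,\qquad \lambda^2\ddot\lambda=-\mu .
\end{equation}
Their energy is a positive multiple of the constant $e=\frac12\dot\lambda^2-\mu/\lambda$. An expanding star with $e>0$ grows linearly, and one with $e<0$ falls back. The \emph{self-similar} star has $e=0$ and $\lambda\sim t^{2/3}$. Along it, inertia, pressure and gravity remain comparable for all time.

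Our main result determines the dynamics near every self-similar star.

\begin{theorem}[Stability and threshold]\label{T:INTRO}
Let $w$ be any GW profile. Consider a sufficiently small perturbation of the associated self-similar expanding star, with the same total mass. Let $E$ be its energy in the center of mass frame.
\begin{enumerate}
\item[(i)] If $E=0$, the solution of \eqref{E:EP} is global. In that frame, and after rescaling by $\lambda(t)$, it converges to the self-similar star.
\item[(ii)] If $E>0$, the solution is global and expands linearly. It stays close to the star \eqref{E:GW} of energy $E$, uniformly in time and in $E$.
\item[(iii)] If $E<0$, the star expands to a radius comparable to $1/|E|$ and then contracts.
\end{enumerate}
\end{theorem}

\begin{remark}
The norms and the quantitative conclusions are given in Theorem~\ref{T:MAIN}. The data may have vorticity and angular momentum, and $\mu$ is not assumed to be small.
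\end{remark}

\begin{remark}
The linearized energy has exactly four negative directions (Proposition~\ref{P:SPECTRAL}). Three are removed by the choice of frame. The fourth is responsible for the alternatives (ii) and (iii).
\end{remark}

\begin{remark}
In case (iii) we follow the star until it has shrunk by any prescribed factor, provided the perturbation is small enough. We do not prove that a singularity forms. The endpoint profile with $w'(R)=0$ violates the physical vacuum condition and is not covered.
\end{remark}

\subsection{Existence and stability theories for expanding stars}

Local well-posedness with a physical vacuum boundary is due to Coutand--Shkoller \cite{CS} and Jang--Masmoudi \cite{JM}. Self-gravitation is included in \cite{GL,LXZ,HJ3,HJL}.

Had\v zi\'c and Jang \cite{HJ1} constructed global solutions of the Euler equations without symmetry by perturbing the affine motions of Sideris \cite{Si}. Their restriction on the adiabatic exponent was removed by Shkoller and Sideris \cite{SS}, and weak self-gravitation was added in \cite{HJ3}. In these works the gas expands linearly and the forces become negligible relative to inertia. Recent radially symmetric results on linear expansion include \cite{DHL} for relativistic gases and \cite{Cao} for viscous Goldreich--Weber stars.

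The stability of \eqref{E:GW} in radial symmetry was studied in \cite{HJ2}. The closest work to ours is that of Had\v zi\'c, Jang and Lam \cite{HJL}. They prove that each linearly expanding Goldreich--Weber star is stable without symmetry, in a neighborhood that depends on the star. For the self-similar star they prove codimension four stability under two restrictions: the perturbation is irrotational, and $\mu$ is close to zero. Theorem~\ref{T:INTRO}(i) removes both. To our knowledge it is new even for radial perturbations when $\mu$ is not small, and so are parts (ii) and (iii).

For the linear theory of static stars we refer to \cite{JMa,LZ}. We use the classical device, also employed there and in \cite{HJL}, of writing the second variation in terms of the density perturbation and expanding in spherical harmonics.

\subsection{Methodology and plan of the paper}

We take from \cite{HJ1} the following strategy. Divide the flow map by the background expansion and pass to a logarithmic time, so that the expansion appears as a friction. Control the vorticity by its own transport law. Commute only with spatial derivatives, adding one power of the enthalpy to the weight for each normal derivative.

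For the self-similar star this leads to an equation of the form
\[
\eta_{ss}+\kappa_0\eta_s+\nabla\mathcal V(\eta)=0,\qquad\kappa_0=\sqrt{\mu/2}.
\]
In contrast to \cite{HJ1}, no decaying factor multiplies the force. Three difficulties follow.

\emph{The sign of the Hessian of $\mathcal V$ matters.} We determine it for all profiles from two elementary pointwise inequalities for $w$ (Lemma~\ref{L:PROFILE}). No perturbation in $\mu$ and no numerical input is used.

\emph{The Hessian has an infinite-dimensional kernel.} It is generated by relabelings of the particles. In the presence of vorticity, $\eta$ converges to an unknown relabeling and not to the identity. We therefore prove decay for the velocity $\eta_s$. Its curl decays by Cauchy's identity, its mean vanishes, and an exact virial identity controls its dilation component. For $\eta$ itself we prove only boundedness.

\emph{The friction is weak.} It cannot absorb linear commutators of top order. We commute with rotations, acting as Lie derivatives, and with Cartesian derivatives. The commutator at $b$ Cartesian derivatives then involves at most $b-1$ of them, so the system is triangular and any positive friction suffices. Norms built from Cartesian and angular derivatives were used by Zeng \cite{Ze} for the damped Euler equations.

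Section~\ref{S:FORM} contains the formulation and the precise theorem. Section~\ref{S:LINEAR} treats the linearized energy, Section~\ref{S:VORT} the vorticity and the gravitational field, and Section~\ref{S:ENERGY} the energy estimates. The theorem is proved in Section~\ref{S:PROOF}. The appendices cover the profile, the commutators, and the weighted spaces.

\section{Formulation and main result}\label{S:FORM}

\subsection{Notation}

Fix a GW profile $w$ and an integer $N\ge24$. Set
\[
\|f\|_a^2=\int_\Omega w^a|f|^2\,dx,
\]
and let $\langle\cdot,\cdot\rangle$ be the inner product of $\|\cdot\|_3$.

Let $\cL_1,\cL_2,\cL_3$ be the Lie derivatives along the three coordinate rotations. On vector fields they have the form $\cL f=(Sx)\cdot\nabla f-Sf$ with $S$ antisymmetric. They commute with $\nabla$ and with multiplication by radial functions, and $\cL x=0$. For a word $I$ in $\{1,2,3\}$ write $\cL^I$ for the corresponding product, and define
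\begin{equation}\label{E:NORM}
\|f\|_{k,a}=\sum_{b+|I|\le k}\|\nabla^b\cL^If\|_{a+b}.
\end{equation}
In particular $\|\nabla f\|_{k-1,4}\lesssim\|f\|_{k,3}$. We identify $\curl f$ with the matrix $\pa_jf^i-\pa_if^j$. Implicit constants depend only on $w$, $N$ and the number $\nu$ in Theorem~\ref{T:MAIN}.

\subsection{Lagrangian formulation}

Let $\zeta(t,\cdot):\Omega\to\Omega(t)$ be the flow map, labeled so that $\rho(t,\zeta)\det\nabla\zeta=w^3$. For a map $\eta$ put $\A=(\nabla\eta)^{-1}$ and $J=\det\nabla\eta$. Define
\[
(P_nT)_i=w^{-n}\pa_k(w^{n+1}T^k_i),\qquad
G[\eta](x)=\int_\Omega K(\eta(x)-\eta(z))\,w^3(z)\,dz,\qquad K(y)=\frac{y}{4\pi|y|^3}.
\]
Then \eqref{E:EP} becomes
\begin{equation}\label{E:LAG}
\zeta_{tt}+F[\zeta]=0,\qquad F[\eta]=\tfrac14P_3(\A J^{-1/3})+G[\eta].
\end{equation}
The force $F$ is the $\langle\cdot,\cdot\rangle$-gradient of
\[
\mathcal W[\eta]=\frac34\int_\Omega w^4J^{-1/3}\,dx-\frac1{8\pi}\iint\frac{w^3(x)w^3(z)}{|\eta(x)-\eta(z)|}\,dx\,dz,
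\]
and $E=\frac12\|\zeta_t\|_3^2+\mathcal W[\zeta]$ is conserved. Since $\mathcal W$ is homogeneous of degree $-1$,
\begin{equation}\label{E:EULERID}
\langle F[\eta],\eta\rangle=-\mathcal W[\eta].
\end{equation}
Let $\Phi_0$ be the potential of $w^3\mathbf 1_\Omega$. By \eqref{E:PROFILE} and radial symmetry,
\begin{equation}\label{E:BALANCE}
F[\mathrm{id}]=\nabla w+\nabla\Phi_0=\mu x\quad\text{in }\Omega .
\end{equation}
Hence $\mathcal W[\mathrm{id}]=-\mu\|x\|_3^2$, and the star \eqref{E:GW} has energy $e\|x\|_3^2$.

We write the initial data as
\begin{equation}\label{E:DATA}
\zeta(0)=\eta_0=x+\theta_0,\qquad\zeta_t(0)=\sqrt{2\mu}\,\eta_0+V_0,\qquad\int_\Omega w^3\theta_0=\int_\Omega w^3V_0=0 .
\end{equation}
The last two conditions are arranged by a translation and a Galilean boost. They imply $\int w^3\zeta=0$ for all $t$. The self-similar star corresponds to $\theta_0=V_0=0$.

\subsection{A self-similar rescaling}

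Put $e=E/\|x\|_3^2$, and let $\lambda$ solve $\lambda^2\ddot\lambda=-\mu$ with $\lambda(0)=1$ and $\dot\lambda(0)=\sqrt{2\mu+2e}$. Thus we compare $\zeta$ with the homologous star of the same energy. Set
\[
\frac{ds}{dt}=\lambda^{-3/2},\qquad\eta=\frac\zeta\lambda=x+\theta,\qquad v=\theta_s,\qquad\kappa=\tfrac12\lambda^{1/2}\dot\lambda,\qquad\kappa_0=\sqrt{\mu/2},
\]
with $s=0$ at $t=0$. Direct differentiation gives
\begin{equation}\label{E:KAPPA}
\lambda_s=2\kappa\lambda,\qquad\kappa_s=\kappa^2-\kappa_0^2=\tfrac12e\lambda,
\end{equation}
and \eqref{E:LAG} turns into $\eta_{ss}+\kappa\eta_s-\mu\eta+F[\eta]=0$. Equivalently,
\begin{equation}\label{E:THETA}
\theta_{ss}+\kappa\theta_s-\mu\theta+\tfrac14P_3\cT(\nabla\theta)+H=0,
\end{equation}
where $\cT(\nabla\theta)=\A J^{-1/3}-\mathrm{Id}$ and $H=G[\eta]-G[\mathrm{id}]$.

If $\Phi_\eta$ denotes the potential of the density $(w^3/J)\circ\eta^{-1}$, the same equation reads
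\begin{equation}\label{E:BERNOULLI}
\pa_i\eta\cdot(v_s+\kappa v)=\pa_i\Pi,\qquad\Pi=\tfrac\mu2|\eta|^2-wJ^{-1/3}-\Phi_\eta\circ\eta .
\end{equation}
The Lagrangian vorticity is
\[
\omega_{ij}=\pa_i\eta\cdot\pa_jv-\pa_j\eta\cdot\pa_iv .
\]
Since $v(0)-V_0$ is a constant multiple of $\eta_0$, the initial value $\omega_0$ is given by the same formula with $(\eta_0,V_0)$ in place of $(\eta,v)$.

\subsection{Main theorem in Lagrangian coordinates}

Our high-order norm is
\[
\cS=\|\theta\|_{N,3}+\|\nabla\theta\|_{N,4}+\|v\|_{N,3}.
\]
By Lemma~\ref{L:WEIGHTED} it controls $\theta$ and $v$ in $C^2(\overline\Omega)$.

If $E<0$, then $\lambda$ increases to $\lambda_{\max}=\mu/|e|$ and then decreases. Given $\nu\in(0,1)$, let $t_*$ be the time at which it has come back down to $\nu\lambda_{\max}$. If $E\ge0$, let $t_*=\infty$.

\begin{theorem}\label{T:MAIN}
Let $w$ be a GW profile, $N\ge24$ and $\nu\in(0,1)$. There are constants $\ve_0,C,\sigma>0$ with the following property. If the data \eqref{E:DATA} satisfy
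\[
\|\theta_0\|_{N,3}+\|\nabla\theta_0\|_{N,4}+\|V_0\|_{N,3}+\|\omega_0\|_{N,4}\le\ve\le\ve_0,
\]
then \eqref{E:LAG} has a unique solution on $[0,t_*)$, and on this interval
\begin{equation}\label{E:GLOBAL}
\cS\le C\ve,\qquad\omega=\lambda^{-1/2}\omega_0 .
\end{equation}
If $E=0$, there is a diffeomorphism $\eta_\infty$ of $\overline\Omega$ that preserves the measure $w^3dx$ and satisfies
\begin{equation}\label{E:CONV}
\|\eta-\eta_\infty\|_{N-1,3}+\|v\|_{N-1,3}\le C\ve(1+t)^{-\sigma}.
\end{equation}
If $E>0$, there is a map $\eta_\infty$ with $\|\eta_\infty-x\|_{N,3}\le C\ve$ such that $\zeta/t$ and $\zeta_t$ both converge to $\sqrt{2e}\,\eta_\infty$ in $\|\cdot\|_{N,3}$ as $t\to\infty$.
\end{theorem}

\begin{remark}
In Eulerian terms, \eqref{E:CONV} implies that $\lambda^3\rho(t,\lambda\,\cdot)\to w^3\mathbf 1_\Omega$ uniformly, and that ${\bf u}-\dot\lambda y/\lambda=o(\dot\lambda)$ uniformly on $\Omega(t)$. In all three cases, \eqref{E:GLOBAL} shows that $\pa\Omega(t)$ lies within $C\ve\lambda$ of the sphere of radius $R\lambda$. Thus Theorem~\ref{T:MAIN} implies Theorem~\ref{T:INTRO}.
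\end{remark}

\subsubsection*{Local well-posedness}

We quote the local theory from \cite[Theorem 3.11]{HJL}, which rests on \cite{JM,HJ3}.

\begin{theorem}\label{T:LWP}
Let $N\ge21$. Suppose that at a time $t_0$ the norm $\cS$ is sufficiently small and $\|\omega\|_{N,4}$ is finite. Then \eqref{E:LAG} has a unique solution on an interval $[t_0,t_0+T_0]$, along which $\cS$ is finite and continuous. The time $T_0$ is bounded below as long as $\|\omega(t_0)\|_{N,4}$ is bounded and $t_0$ ranges over a compact interval on which $\lambda>0$.
\end{theorem}

The cited works use radial and angular derivatives near the boundary, with one power of $w$ for each radial derivative. Those norms are equivalent to \eqref{E:NORM}. They measure the Eulerian curl of $v$, which is $\A^\top\omega\A$, and by Lemma~\ref{L:WEIGHTED} this is controlled by $\|\omega\|_{N,4}$ and $\cS$. The choice of $\lambda$ plays no role on bounded time intervals, since changing it multiplies $\eta$ by a smooth function of time.

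\subsubsection*{A priori assumptions}

The functional $E$ vanishes on the self-similar star, so $|e|\lesssim\ve$. Hence $\cS(0)\lesssim\ve$ and $|\kappa(0)-\kappa_0|\lesssim\ve$. In Sections~\ref{S:VORT} and~\ref{S:ENERGY} we consider a solution on an interval $0\le s\le T$ and assume that
\begin{equation}\label{E:APRIORI}
\cS(s)\le\ve^{3/4},\qquad0\le s\le T .
\end{equation}
For small $\ve$ this gives $\|\nabla\theta\|_\infty\le\frac12$, and so $|\eta(x)-\eta(z)|\ge\frac12|x-z|$.

Let $\delta\in(0,\kappa_0/2)$ be a small constant, to be fixed independently of $\ve$. Let $s_1$ be the first time at which $|\kappa-\kappa_0|=\delta$. It is infinite exactly when $E=0$. On $[0,s_1)$, \eqref{E:KAPPA} gives $\kappa\ge\kappa_0/2$ and $\kappa_{ss}=2\kappa\kappa_s$. So $|\kappa_s|$ is either zero or exponentially increasing there, and
\begin{equation}\label{E:KS}
|\kappa_s|\lesssim\delta,\qquad\int_0^{s_1}|\kappa_s|\,ds\le\delta,\qquad\int_0^{s_1}|\kappa_s|^{1/N}ds\lesssim1,\qquad\lambda^{-1/2}\le \exp(-\kappa_0s/2).
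\end{equation}

\section{The linearized energy}\label{S:LINEAR}

\subsection{Density perturbations}

Let $\mathcal G$ be the space of functions $g$ with $\|g\|_{-2}<\infty$ and $\int_\Omega g=0$, extended by zero outside $\Omega$. On $\mathcal G$ define
\[
\fq(g)=\frac13\|g\|_{-2}^2-\int g\,(-\Delta)^{-1}g,
\]
and write $\fq(\cdot,\cdot)$ for the associated bilinear form.

\begin{proposition}\label{P:SPECTRAL}
For every GW profile there is $c>0$ such that
\[
\fq(g)\ge c\|g\|_{-2}^2\qquad\text{for all $g\in\mathcal G$ with }\ \int xg=0,\quad\int|x|^2g=0 .
\]
The form $\fq$ is nondegenerate on $\mathcal G$ and has exactly four negative directions.
\end{proposition}

\begin{proof}
The second term of $\fq$ is weakly continuous. It therefore suffices to prove that $\fq(g)>0$ for nonzero $g$ satisfying the constraints. The form and the constraints split according to the degree $\ell$ of spherical harmonics. Put $u=(-\Delta)^{-1}g$. Then
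\[
\int_{\R^3}|\nabla u|^2=\int gu\le\Big(\frac13\|g\|_{-2}^2\Big)^{1/2}\Big(\int_\Omega3w^2u^2\Big)^{1/2}.
\]
Consequently $\fq(g)>0$ as soon as
\begin{equation}\label{E:BS}
\int_\Omega3w^2u^2<\int_{\R^3}|\nabla u|^2 .
\end{equation}

\emph{Degrees $\ell\ge2$.} Hardy's inequality and the angular eigenvalue $\ell(\ell+1)\ge6$ give $\int|\nabla u|^2\ge\frac{25}4\int u^2/r^2$. By Lemma~\ref{L:PROFILE}(c), $3w^2\le6/r^2$. This proves \eqref{E:BS}.

\emph{Degree $\ell=1$.} We may take $u=f(r)x_i/r$. The dipole moment of $g$ vanishes, so $f=0$ for $r\ge R$. The function $\phi=-w'$ is positive on $(0,R]$ by Lemma~\ref{L:PROFILE}(a). Differentiating \eqref{E:PROFILE} shows that $\phi''+2\phi'/r-2\phi/r^2+3w^2\phi=0$. Hence
\[
\int_0^R\Big(f'^2+\frac{2f^2}{r^2}-3w^2f^2\Big)r^2dr=\int_0^R\phi^2\big((f/\phi)'\big)^2r^2dr .
\]
The right-hand side is positive, since $f\ne0$, $f(R)=0$ and $\phi(R)>0$. This proves \eqref{E:BS}.

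\emph{Degree $\ell=0$.} First let $g$ be smooth and compactly supported in $\Omega$. Write
\[
m(r)=\int_0^rg(\tau)\tau^2d\tau=w^3r^3\varphi(r),\qquad d\mathfrak m=w^3r^4dr .
\]
The constraints say that $\varphi$ vanishes near $R$ and that $\int\varphi\,d\mathfrak m=0$. Using $(w+rw')'=r(3\mu-w^3)$ and integrating by parts, we find
\begin{equation}\label{E:RADIAL}
\frac{\fq(g)}{4\pi}=\int_0^R\Big(\frac{m'^2}{3w^2r^2}-\frac{m^2}{r^2}\Big)dr=\frac13\int_0^Rw^4r^4\varphi'^2dr-3\mu\int\varphi^2d\mathfrak m .
\end{equation}
We estimate the spectral gap by the test function method of Chen and Wang \cite{CW}. Let
\[
k=-\frac{(w^2r^4)'}{w^3r^4}=-\frac{2w'}{w^2}-\frac4{rw}.
\]
Then $\int_\tau^Rk\,d\mathfrak m=-\int_0^\tau k\,d\mathfrak m=w^2(\tau)\tau^4$. By \eqref{E:PROFILE} and Lemma~\ref{L:PROFILE}(b),
\[
w^2k'=\frac{4(w+rw')^2}{r^2w}+2w^3-6\mu\ge18\mu .
\]
Let $|\mathfrak m|$ be the total mass of $\mathfrak m$. The Cauchy--Schwarz inequality and Fubini's theorem give
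\begin{align*}
|\mathfrak m|\int\varphi^2d\mathfrak m&=\iint_{r_1<r_2}(\varphi(r_2)-\varphi(r_1))^2\,d\mathfrak m\,d\mathfrak m\\
&\le\iint_{r_1<r_2}(k(r_2)-k(r_1))\int_{r_1}^{r_2}\frac{\varphi'^2}{k'}\,d\tau\,d\mathfrak m\,d\mathfrak m\\
&=|\mathfrak m|\int_0^R\frac{\varphi'^2}{k'}w^2\tau^4d\tau\le\frac{|\mathfrak m|}{18\mu}\int_0^Rw^4r^4\varphi'^2dr .
\end{align*}
With \eqref{E:RADIAL} this yields $\fq(g)\ge12\pi\mu\int\varphi^2d\mathfrak m$. By density and Fatou's lemma, the same inequality holds for every radial $g$ satisfying the constraints. The first assertion follows.

Finally, let $g_i=\pa_i(w^3)$ for $i=1,2,3$, and let $g_0=\dv(w^3x)$. Applying $\pa_i$ and $1+x\cdot\nabla$ to the identity $w+\Phi_0=\frac\mu2|x|^2+\mathrm{const}$ gives
\[
\fq(g_i,g)=\mu\int x_ig,\qquad\fq(g_0,g)=\frac{3\mu}2\int|x|^2g\qquad(g\in\mathcal G).
\]
So $g_0,\dots,g_3$ are mutually $\fq$-orthogonal and $\fq$ is negative on each of them. Their $\fq$-orthogonal complement is exactly the constrained subspace.
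\end{proof}

\subsection{Displacements}

Let $V$ be the space of vector fields with norm $\|\varphi\|_V^2=\|\varphi\|_3^2+\|\nabla\varphi\|_4^2$. For a function $f$ write $[f]=f(x)-f(z)$. Put $\nabla_\eta\varphi=(\nabla\varphi)\A$ and
\begin{equation}\label{E:BFORM}
\fB_n(\varphi)=\frac14\int_\Omega w^{n+1}J^{-1/3}\Big(\tr\big((\nabla_\eta\varphi)^2\big)+\frac13(\tr\nabla_\eta\varphi)^2\Big)dx .
\end{equation}
This is the quadratic form of the operator $\varphi\mapsto\frac14P_n(\cT'(\nabla\theta)\nabla\varphi)$ on $L^2(w^n)$. Since $\tr(M^2)=|M|^2-\frac12|M-M^\top|^2$, small $\|\nabla\theta\|_\infty$ gives
\begin{equation}\label{E:GARDING}
\fB_n(\varphi)\ge c\|\nabla\varphi\|_{n+1}^2-C\|\curl\varphi\|_{n+1}^2 .
\end{equation}
The Hessian of $\mathcal W-\frac\mu2\|\cdot\|_3^2$ at $\eta$ is
\[
\cQ_\eta(\varphi)=\fB_3(\varphi)-\mu\|\varphi\|_3^2+\frac12\iint w^3(x)w^3(z)\,[\varphi]\cdot\nabla K([\eta])[\varphi]\,dx\,dz .
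\]
By Lemma~\ref{L:WEIGHTED}(e), $\iint w^3w^3|x-z|^{-3}|[\varphi]|^2\lesssim\|\varphi\|_V^2$. Therefore $\cQ_\eta$ is bounded on $V$, and
\begin{equation}\label{E:QPERT}
|\cQ_\eta(\varphi)-\cQ_{\mathrm{id}}(\varphi)|\lesssim\|\nabla\theta\|_\infty\|\varphi\|_V^2,\qquad|(\pa_s\cQ_\eta)(\varphi)|\lesssim\|\nabla v\|_\infty\|\varphi\|_V^2 .
\end{equation}

\begin{proposition}\label{P:COERCIVE}
If $\|\nabla\theta\|_\infty$ is small, then every $\varphi\in V$ with $\int w^3\varphi=0$ satisfies
\[
\cQ_\eta(\varphi)\ge c\|\varphi\|_V^2-C\big(\|\curl\varphi\|_4^2+\langle\varphi,x\rangle^2\big).
\]
\end{proposition}

\begin{proof}
By \eqref{E:QPERT} we may take $\eta=\mathrm{id}$. Let $g=\dv(w^3\varphi)$. Hardy's inequality \eqref{E:HARDY} shows that $\varphi\mapsto g$ is bounded from $V$ to $\mathcal G$. For smooth $\varphi$, integration by parts gives
\begin{equation}\label{E:B3}
\fB_3(\varphi)=\frac13\|g\|_{-2}^2+\int w^3\,\varphi\cdot(\nabla^2w)\varphi .
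\end{equation}
Mollifying $K$, expanding $[\varphi]$ and passing to the limit, we see that the double integral term of $\cQ_{\mathrm{id}}$ equals
\[
\int w^3\varphi\cdot(\nabla^2\Phi_0)\varphi-\int g(-\Delta)^{-1}g .
\]
By \eqref{E:BALANCE} the three terms without $g$ cancel, so $\cQ_{\mathrm{id}}(\varphi)=\fq(g)$. These identities extend to $V$ by density. Now $\int xg=0$ and $\int|x|^2g=-2\langle\varphi,x\rangle$. Proposition~\ref{P:SPECTRAL} thus gives
\[
\cQ_{\mathrm{id}}(\varphi)\ge c\|g\|_{-2}^2-C\langle\varphi,x\rangle^2 .
\]

It remains to prove $\|\varphi\|_V\lesssim\|g\|_{-2}+\|\curl\varphi\|_4$. By \eqref{E:GARDING} and \eqref{E:B3}, this holds with $\|\varphi\|_3$ added on the right. The embedding $V\subset L^2(w^3)$ is compact, so we need only show that $g=0$ and $\curl\varphi=0$ force $\varphi=0$. In that case $\varphi=\nabla\psi$. Testing $g=0$ against $\psi(\tau x)$ and letting $\tau\uparrow1$ gives $\|\varphi\|_3=0$.
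\end{proof}

\section{Vorticity and gravity estimates}\label{S:VORT}

From now on $D=\pa^\gamma\cL^I$ denotes an operator of order $|D|=|\gamma|+|I|\le N$, and $b=|\gamma|$.

\subsection{The vorticity}

\begin{proposition}\label{P:VORT}
We have $\omega=\lambda^{-1/2}\omega_0$. Under \eqref{E:APRIORI},
\[
\|\curl\theta(s)\|_{N,4}\lesssim\ve+\ve\int_0^s\lambda^{-1/2}ds'+\ve^{3/4}\int_0^s\|v\|_{N-1,3}\,ds' .
\]
\end{proposition}

\begin{proof}
By \eqref{E:BERNOULLI}, $(\pa_s+\kappa)(\pa_i\eta\cdot v)=\pa_i(\Pi+\frac12|v|^2)$. Taking the curl gives Cauchy's identity $\omega_s+\kappa\omega=0$. With \eqref{E:KAPPA} this proves the first claim. Therefore
\begin{equation}\label{E:CURLV}
(\curl v)_{ij}=\lambda^{-1/2}(\omega_0)_{ij}-\pa_i\theta\cdot\pa_jv+\pa_j\theta\cdot\pa_iv .
\end{equation}
Apply $D$. The quadratic terms become contractions of $D_1\nabla\theta\otimes D_2\nabla v$ with $|D_1|+|D_2|\le N$. When $|D_2|>N/2$, write such a term as
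\[
\pa_s(D_1\nabla\theta\otimes D_2\nabla\theta)-D_1\nabla v\otimes D_2\nabla\theta .
\]
In all terms that are not total $s$-derivatives, at most $N/2$ derivatives now fall on $\nabla v$. By Lemma~\ref{L:WEIGHTED}(a), their $\|\cdot\|_{4+b}$ norms are bounded by a constant times
\[
\|\nabla\theta\|_{N,4}\|\nabla v\|_{\lfloor N/2\rfloor+10,4}\lesssim\ve^{3/4}\|v\|_{N-1,3}.
\]
The products under $\pa_s$ have norm $O(\cS^2)=O(\ve^{3/2})$. Integration in $s$ completes the proof.
\end{proof}

\subsection{The gravitational field}

The next estimate says that gravity is of lower order. As in \cite{HJ3}, we estimate tangential derivatives from the integral formula and recover the others from the divergence and the curl.

\begin{proposition}\label{P:GRAVITY}
Under \eqref{E:APRIORI}, for every $\varrho>0$ there is $C_\varrho$ such that
\[
\|\theta\|_{N,3}+\|H\|_{N,3}\le\varrho\|\nabla\theta\|_{N,4}+C_\varrho\|\theta\|_3 .
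\]
\end{proposition}

\begin{proof}
By density and lower semicontinuity we may assume that $\theta$ is smooth on $\overline\Omega$. Then so is $H$, by classical potential theory.

The map $\eta\mapsto G[\eta]$ commutes with rotations. Hence for $|I|\ge1$ the field $\cL^IH=\cL^IG[\eta]$ is a finite sum of terms
\[
\int_\Omega\nabla^kK([\eta])\big([\cL^{I_1}\theta],\dots,[\cL^{I_k}\theta]\big)\,w^3(z)\,dz,\qquad k\ge1,\quad|I_1|+\dots+|I_k|=|I| .
\]
Let $I_1$ be the longest word. The others have length at most $N/2$, so $|[\cL^{I_j}\theta]|\lesssim|x-z|$ for $j\ge2$ by Lemma~\ref{L:WEIGHTED}(a). The term is therefore bounded pointwise by $C\cK(\cL^{I_1}\theta)$, with $\cK$ as in Lemma~\ref{L:WEIGHTED}(e). The mean value theorem likewise gives $|H|\lesssim\cK\theta$. So for every $\varrho>0$,
\begin{equation}\label{E:HTAN}
\sum_{|I|\le N}\|\cL^IH\|_3\le\varrho\|\nabla\theta\|_{N,4}+C_\varrho\|\theta\|_{N,3}.
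\end{equation}

Next, $(\nabla G[\eta])\A=\nabla^2\Phi_\eta\circ\eta$ is symmetric with trace $w^3/J$. It follows that $\dv H$ and $\curl H$ are linear combinations of $w^3(J^{-1}-1)$ and the entries of $(\nabla H+\nabla^2\Phi_0)(\A-\mathrm{Id})$. The function $\Phi_0$ is smooth on $\overline\Omega$ by \eqref{E:BALANCE}. Lemma~\ref{L:WEIGHTED}(a) then gives
\[
\|\dv H\|_{N-1,4}+\|\curl H\|_{N-1,4}\lesssim\|\theta\|_{N,3}(1+\|H\|_{N,3}).
\]
For $b\ge1$ and $b+|I|\le N$, apply Lemma~\ref{L:WEIGHTED}(d) with $a=3+b$ to $\nabla^{b-1}\cL^IH$. We obtain
\[
\|\nabla^b\cL^IH\|_{3+b}\lesssim\|\theta\|_{N,3}(1+\|H\|_{N,3})+\sum_{|I'|\le|I|+1}\|\nabla^{b-1}\cL^{I'}H\|_{2+b}.
\]
Induct on $b$, starting from \eqref{E:HTAN}, and absorb the small term $\|\theta\|_{N,3}\|H\|_{N,3}$. This shows that $\|H\|_{N,3}$ obeys a bound of the form \eqref{E:HTAN}. Lemma~\ref{L:WEIGHTED}(c) finishes the proof.
\end{proof}

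\section{Energy estimates}\label{S:ENERGY}

\subsection{Energy identities}

We use the following standard estimate for a damped wave equation twice.

\begin{lemma}\label{L:DAMPED}
Let $X_1\subset X_0$ be Hilbert spaces with $\|\cdot\|_{X_0}\le\|\cdot\|_{X_1}$. Let $B_s$ be symmetric forms on $X_1$ of norm at most $C_0$. Suppose that $u_{ss}+\kappa u_s+B_su=f$ and that
\[
B_s(u(s))\ge c_0\|u(s)\|_{X_1}^2-r(s)^2 .
\]
If $|\kappa-\kappa_0|$ and the norm of $\pa_sB_s$ are small in terms of $\kappa_0,c_0,C_0$, then for some $c_1>0$ the quantity $Y=\|u_s\|_{X_0}^2+\|u\|_{X_1}^2$ satisfies
\[
Y(s)\lesssim\exp(-c_1s)Y(0)+r(s)^2+\int_0^s\exp(-c_1(s-s'))\big(r^2+\|f\|_{X_0}^2\big)ds' .
\]
\end{lemma}

\begin{proof}
Let $\beta=\kappa_0/2$ and $2\mathcal E=\|u_s+\beta u\|_{X_0}^2+\beta^2\|u\|_{X_0}^2+B_s(u)$. Then $cY-r^2\le\mathcal E\le CY$, and
\[
\mathcal E'=-(\kappa-\beta)\|u_s\|_{X_0}^2-\beta B_s(u)+\tfrac12(\pa_sB_s)(u)+\beta(\kappa_0-\kappa)(u,u_s)_{X_0}+(f,u_s+\beta u)_{X_0}.
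\]
Hence $\mathcal E'\le-cY+C(r^2+\|f\|_{X_0}^2)\le-c_1\mathcal E+C(r^2+\|f\|_{X_0}^2)$.
\end{proof}

At top order, such identities are justified as usual by regularizing in time.

The dilation mode is governed by an exact identity.

\begin{lemma}\label{L:VIRIAL}
The function $\alpha=\langle v,\eta\rangle$ satisfies
\[
\alpha_s+3\kappa\alpha=\tfrac12\|v\|_3^2-2\kappa_s\big(\|\eta\|_3^2-\|x\|_3^2\big).
\]
\end{lemma}

\begin{proof}
The equation for $\eta$ and \eqref{E:EULERID} give
\[
\alpha_s=\|v\|_3^2-\kappa\alpha+\mu\|\eta\|_3^2+\mathcal W[\eta].
\]
Since $\zeta_t=\lambda^{-1/2}(v+2\kappa\eta)$, conservation of energy reads
\[
\mathcal W[\eta]=\lambda e\|x\|_3^2-\tfrac12\|v+2\kappa\eta\|_3^2 .
\]
Substitute this and use $2\kappa^2-\mu=\lambda e=2\kappa_s$.
\end{proof}

\subsection{Decay of the velocity}

\begin{proposition}\label{P:DECAY}
If $\delta$ and $\ve$ are small, there is $c_2>0$ such that, under \eqref{E:APRIORI} and for $s\le T_1:=\min(T,s_1)$,
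\begin{equation}\label{E:DECAY}
\|v\|_3+\|v_s\|_3\lesssim\ve\big(\exp(-c_2s)+|\kappa_s|\big),\qquad\|\theta\|_3\lesssim\ve,\qquad\int_0^{T_1}\|v\|_{N-1,3}\,ds\lesssim\ve^{3/4}.
\end{equation}
\end{proposition}

\begin{proof}
Differentiating the equation for $\eta$ in $s$ gives
\[
v_{ss}+\kappa v_s+\cQ_\eta v=-\kappa_sv .
\]
Also $\int w^3v=0$. By \eqref{E:QPERT} and Proposition~\ref{P:COERCIVE}, Lemma~\ref{L:DAMPED} applies with $X_0=L^2(w^3)$, $X_1=V$ and
\[
r=C\big(\|\curl v\|_4+|\langle v,x\rangle|\big).
\]
Here $Y=\|v_s\|_3^2+\|v\|_V^2$, and \eqref{E:THETA} shows that $Y(0)\lesssim\ve^2$. Put $c_2=\min(c_1/4,\kappa_0/2)$ and
\[
\Theta=\sup_{[0,T_1]}\|\theta\|_3,\qquad M(s)=\ve\exp(-c_2s)+\Theta|\kappa_s|,\qquad Z=\sup_{[0,T_1]}\frac{Y^{1/2}}M .
\]
Since $|\kappa_s|$ is nondecreasing, $M(s')\le\exp(c_2(s-s'))M(s)$ for $s'\le s$.

The right-hand side in Lemma~\ref{L:VIRIAL} is $O\big((1+\ve^{3/4}Z)M\big)$. Moreover $3\kappa\ge3c_2$ and $|\alpha(0)|\lesssim\ve$. Therefore $|\alpha|\lesssim(1+\ve^{3/4}Z)M$. Now use $\langle v,x\rangle=\alpha-\langle v,\theta\rangle$, together with \eqref{E:CURLV} and \eqref{E:KS}, to get
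\[
r\lesssim(1+\ve^{3/4}Z)M,\qquad\|\kappa_sv\|_3\lesssim\delta ZM .
\]
Lemma~\ref{L:DAMPED} gives $Z\lesssim1+(\ve^{3/4}+\delta)Z$, and so $Z\lesssim1$.

Integrating $\|v\|_3\lesssim M$ and using \eqref{E:KS}, we find $\Theta\lesssim\ve+\delta\Theta$. Thus $\Theta\lesssim\ve$, which proves the first two estimates. Finally, by Lemma~\ref{L:WEIGHTED}(b),
\[
\|v\|_{N-1,3}\lesssim\|v\|_3^{1/N}\cS^{1-1/N}\lesssim\ve^{3/4}\big(\exp(-c_2s)+|\kappa_s|\big)^{1/N},
\]
and the third estimate follows from \eqref{E:KS}.
\end{proof}

\subsection{High-order estimates}

For $0\le b\le N$ let
\[
\cS_b=\sum_{|\gamma|=b,\ |I|\le N-b}\big(\|Dv\|_{3+b}+\|D\theta\|_{3+b}+\|\nabla D\theta\|_{4+b}\big).
\]
Then $\sum_b\cS_b$ is comparable to $\cS$.

\begin{lemma}\label{L:COMMUTED}
Under \eqref{E:APRIORI}, the field $u=D\theta$ solves
\begin{equation}\label{E:COMMUTED}
u_{ss}+\kappa u_s+\tfrac14P_{3+b}\big(\cT'(\nabla\theta)\nabla u\big)=f_D,
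\end{equation}
where
\begin{equation}\label{E:SOURCE}
\|f_D\|_{3+b}\lesssim\sum_{b'<b}\cS_{b'}+\|\theta\|_{N,3}+\|H\|_{N,3}+\cS^2 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\cT$ commutes with conjugation by rotations. So the chain rule holds for Lie derivatives as well as for Cartesian ones, and
\[
D\cT(\nabla\theta)=\cT'(\nabla\theta)\nabla u+\cN_D .
\]
For $|D|\ge1$, $\cN_D$ is a sum of products of at least two factors $D_j\nabla\theta$, with coefficients that are smooth functions of $\nabla\theta$. Each factor has order at most $|D|-1$, and each product contains $b$ Cartesian derivatives in total, not counting those in $\nabla\theta$. For $|D|=0$, $\cN_D$ is a smooth function of $\nabla\theta$ that vanishes to second order.

In $\cN_D$ and $\nabla\cN_D$ the highest factor has order at most $N$, and the others have order at most $(N+1)/2$. Lemma~\ref{L:WEIGHTED}(a) gives
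\[
\|\cN_D\|_{4+b}+\|\nabla\cN_D\|_{5+b}\lesssim\cS^2 .
\]
By \eqref{E:HARDY} it follows that
\[
\|P_{3+b}\cN_D\|_{3+b}\lesssim\|\nabla\cN_D\|_{5+b}+\|\cN_D\|_{3+b}\lesssim\cS^2 .
\]
Lemma~\ref{L:COMM}, applied to $\cL^I\cT$, shows that
\[
\|DP_3\cT-P_{3+b}D\cT\|_{3+b}\lesssim\sum_{b'<b}\ \sum_{|I'|\le|I|+1}\|\nabla^{b'}\cL^{I'}\cT\|_{4+b'}\lesssim\sum_{b'<b}\cS_{b'}+\cS^2 .
\]
Applying $D$ to \eqref{E:THETA} now gives the result. The remaining part of $f_D$ is $\mu u-DH$.
\end{proof}

\begin{proposition}\label{P:HIGH}
If $\delta$ and $\ve$ are small, then under \eqref{E:APRIORI} we have $\cS\lesssim\ve$ on $[0,T_1]$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{L:DAMPED} to \eqref{E:COMMUTED}, with
\[
X_0=L^2(w^{3+b}),\qquad\|u\|_{X_1}^2=\|u\|_{3+b}^2+\|\nabla u\|_{4+b}^2,\qquad B_s=\fB_{3+b}.
\]
There are no boundary terms, since \eqref{E:HARDY} implies that $C_c^\infty(\Omega)$ is dense in $X_1$. The norm of $\pa_sB_s$ is $O(\|\nabla v\|_\infty)$. By \eqref{E:GARDING} we may take
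\[
r=C\big(\|\theta\|_{N,3}+\|\curl\theta\|_{N,4}\big).
\]
Propositions~\ref{P:VORT} and~\ref{P:DECAY} and \eqref{E:KS} give $\|\curl\theta\|_{N,4}\lesssim\ve$. Taking suprema over $[0,T_1]$, we obtain
\[
\sup\cS_b\lesssim\ve+\sum_{b'<b}\sup\cS_{b'}+\sup\big(\|\theta\|_{N,3}+\|H\|_{N,3}\big).
\]
By induction on $b$ and Proposition~\ref{P:GRAVITY},
\[
\sup\cS\le C\big(\ve+\varrho\sup\cS+C_\varrho\sup\|\theta\|_3\big),
\]
where $C$ does not depend on $\varrho$. Choose $\varrho=1/(2C)$ and use \eqref{E:DECAY}.
\end{proof}

We now fix $\delta$ so that Propositions~\ref{P:DECAY} and~\ref{P:HIGH} hold.

\section{Nonlinear energy inequality and proof of the main theorem}\label{S:PROOF}

\emph{Step 1. The solution after time $s_1$.} Suppose that $E\ne0$, and let $s_*$ be the value of $s$ that corresponds to $t_*$. We integrate the Riccati equation \eqref{E:KAPPA}.

If $E>0$, then $\kappa$ increases from $\kappa_0+\delta$ at $s_1$ to $\infty$ at $s_*$. If $E<0$, then $\kappa^2=\kappa_0^2(1-\lambda/\lambda_{\max})$, so $\kappa$ decreases from $\kappa_0-\delta$ to $-\kappa_0\sqrt{1-\nu}$. In both cases
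\[
s_*-s_1=\int\frac{d\kappa}{\kappa^2-\kappa_0^2}\lesssim1,\qquad\kappa\ge-\kappa_0,\qquad\lambda^{-1/2}\lesssim1\quad\text{on }[s_1,s_*),
\]
uniformly in $E$.

Assume \eqref{E:APRIORI} with $s_1<T<s_*$. Proposition~\ref{P:VORT} and \eqref{E:DECAY} still give $\|\curl\theta\|_{N,4}\lesssim\ve$ on $[0,T]$. Also $\|f_D\|_{3+b}\lesssim\cS$, by \eqref{E:SOURCE} and Proposition~\ref{P:GRAVITY}. From \eqref{E:COMMUTED} we get
\begin{align*}
\frac12\frac d{ds}\Big(\|u_s\|_{3+b}^2+\|u\|_{3+b}^2+\fB_{3+b}(u)\Big)
&=-\kappa\|u_s\|_{3+b}^2+\int w^{3+b}(f_D+u)\cdot u_s+\frac12(\pa_s\fB_{3+b})(u)\\
&\le C\cS^2 .
\end{align*}
Only the lower bound on $\kappa$ is used here. Sum over $D$, integrate from $s_1$, and apply \eqref{E:GARDING} and Proposition~\ref{P:HIGH}. This gives
\[
\cS(s)^2\lesssim\ve^2+\int_{s_1}^s\cS(s')^2\,ds' .
\]
By Gr\"onwall's inequality, $\cS\lesssim\ve$ on $[s_1,T]$.

\medskip
\emph{Step 2. Continuation.} We have shown that \eqref{E:APRIORI} implies $\cS\le C\ve$ on $[0,T]$ for every $T<s_*$. Here $s_*=\infty$ if $E=0$, and $C$ is independent of $T$, $E$ and $\ve$. For small $\ve$ this strictly improves \eqref{E:APRIORI}. The vorticity $\omega=\lambda^{-1/2}\omega_0$ stays bounded in $\|\cdot\|_{N,4}$. Theorem~\ref{T:LWP} and continuity give existence and uniqueness on $[0,t_*)$, together with \eqref{E:GLOBAL}.

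If $E>0$, then $s_*<\infty$ and $\|v\|_{N,3}\le C\ve$. So $\eta$ converges in $\|\cdot\|_{N,3}$ to a limit $\eta_\infty$ with $\|\eta_\infty-x\|_{N,3}\le C\ve$. Since $\dot\lambda\to\sqrt{2e}$ and $\zeta_t=\dot\lambda\eta+\lambda^{-1/2}v$, the assertion for $E>0$ follows.

\medskip
\emph{Step 3. The limit when $E=0$.} Now $\kappa\equiv\kappa_0$, $\lambda=\exp(2\kappa_0s)$, and $\lambda$ is comparable to $(1+t)^{2/3}$. By \eqref{E:DECAY}, \eqref{E:GLOBAL} and Lemma~\ref{L:WEIGHTED}(b),
\[
\|v\|_{N-1,3}\lesssim\ve\exp(-c_2s/N).
\]
This proves \eqref{E:CONV} for some map $\eta_\infty$, which is $O(\ve)$-close to the identity in $C^2$.

Let $\rho_\infty$ be the density of the image of $w^3dx$ under $\eta_\infty$, and let $\Phi_\infty$ be its potential. It remains to show that $g:=\rho_\infty-w^3\mathbf 1_\Omega$ vanishes. We know that $\int g=0$ and $\|g\|_\infty\lesssim\ve$.

Both $v$ and $v_s$ tend to zero, so \eqref{E:BERNOULLI} shows that $\Pi$ is constant in the limit. Hence there are constants $C_\infty$ and $C_0$ such that the functions
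\[
\Psi=C_\infty+\tfrac\mu2|y|^2-\Phi_\infty,\qquad\Psi_0=C_0+\tfrac\mu2|y|^2-\Phi_0
\]
equal $\rho_\infty^{1/3}$ on $\eta_\infty(\overline\Omega)$ and $w$ on $\overline\Omega$, respectively. With $c=C_\infty-C_0$ we have
\[
\Psi-\Psi_0=c+(-\Delta)^{-1}g,
\]
and this difference is $O(\ve)$ in $C^1$.

Since $w'(R)<0$, there is a fixed $R'>R$ such that $\pa_r\Psi_0<0$ on the closed shell $2R-R'\le r\le R'$. For small $\ve$ the same holds for $\Psi$. The boundary of $\eta_\infty(\Omega)$ lies in this shell, and $\Psi$ vanishes on it. Thus $\Psi\le0$ on $B_{R'}\setminus\eta_\infty(\Omega)$. On $B_{R'}$ we therefore have $g=\Psi_+^3-(\Psi_0)_+^3$. The function $\tau\mapsto\tau_+^3$ is $C^2$, so
\begin{equation}\label{E:UNIQUE}
\big\|g-3w^2\mathbf 1_\Omega\big(c+(-\Delta)^{-1}g\big)\big\|_\infty\lesssim(\|g\|_\infty+|c|)^2 .
\end{equation}

Consider the linear map
\[
(g,c)\longmapsto\Big(g-3w^2\mathbf 1_\Omega\big(c+(-\Delta)^{-1}g\big),\ \int g\Big)
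\]
on $L^\infty(B_{R'})\times\R$. It is a compact perturbation of the identity. An element of its kernel has $g\in\mathcal G$ and $\fq(g,\cdot)=0$ on $\mathcal G$. By Proposition~\ref{P:SPECTRAL} this forces $g=0$, and then $c=0$. So the map is bounded below, and \eqref{E:UNIQUE} gives
\[
\|g\|_\infty+|c|\lesssim(\|g\|_\infty+|c|)^2 .
\]
The left-hand side is $O(\ve)$, so it vanishes for small $\ve$. This completes the proof of Theorem~\ref{T:MAIN}. \qed

\appendix

\section{Pointwise bounds for the profile}

\begin{lemma}\label{L:PROFILE}
Every GW profile satisfies:
\begin{enumerate}
\item[(a)] $w''(0)<0$, and $w'<0$ on $(0,R]$;
\item[(b)] $(w+rw')^2\ge r^2w\,(6\mu-\frac12w^3)$ on $(0,R]$;
\item[(c)] $r^2w^2\le2$ on $[0,R]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $\frac12w'^2+\frac14w^4-3\mu w$ has derivative $-2w'^2/r\le0$ and is positive at $R$. So $w^3>12\mu$ at every critical point of $w$. By \eqref{E:PROFILE}, every critical point, including $r=0$, is then a nondegenerate maximum. Hence $r=0$ is the only one.

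(b) The function $h=rw$ solves $h''=3\mu r-h^3/r^2$. Therefore
\[
\Big(\frac{h'^2}2+\frac{h^4}{4r^2}-3\mu rh\Big)'=-\frac{h^4}{2r^3}-3\mu h\le0 .
\]
The expression in parentheses is positive at $R$, and hence on $(0,R]$. This is (b).

(c) Let $h$ attain its maximum at $r_0\in(0,R)$, and put $w_0=w(r_0)$. Then $-w'(r_0)/r_0=w_0/r_0^2$, and (b) gives $\mu\le w_0^3/12$. By (a), the function
\[
-\frac{w'(r)}r=\int_0^1w^3(\tau r)\,\tau^2d\tau-\mu
\]
is decreasing. So $-w'(r)\ge rw_0/r_0^2$ for $r\le r_0$. Integrating, we get $w(\tau r_0)\ge\frac12(3-\tau^2)w_0$ for $0\le\tau\le1$. Inserting this in the last display gives
\[
\frac{w_0}{r_0^2}\ge w_0^3\Big(\int_0^1\frac{(3-\tau^2)^3}8\,\tau^2d\tau-\frac1{12}\Big)=w_0^3\Big(\frac{188}{315}-\frac1{12}\Big)>\frac{w_0^3}2 .\qedhere
\]
\end{proof}

\section{Commutators}

\begin{lemma}\label{L:COMM}
The Lie derivatives $\cL_j$ commute with $P_n$. If $|\gamma|=b$, then $\pa^\gamma P_3T-P_{3+b}\pa^\gamma T$ is a linear combination of components of $\nabla^{b'}T$ and $\nabla^{b'}\cL_jT$ with $b'\le b-1$. The coefficients are smooth on $\overline\Omega$.
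\end{lemma}

\begin{proof}
The first statement holds because $w$ is radial. For the second, write $P_nT=w\,\pa_kT^k+(n+1)\pa_kw\,T^k$ and use $\pa_kw=x_kw'/r$. This gives
\[
\pa_jP_nT=P_{n+1}\pa_jT+\frac{w'}r(x_j\pa_k-x_k\pa_j)T^k+(n+1)\pa_j\pa_kw\,T^k .
\]
The function $w'/r$ is smooth on $\overline\Omega$. Each $x_j\pa_k-x_k\pa_j$ differs from a Lie derivative by a constant matrix. The claim follows by induction on $b$.
\end{proof}

\section{Weighted spaces, Hardy inequalities, and embeddings}

The weight $w$ is comparable to the distance $d=R-|x|$ to the boundary. Hardy's inequality \cite{KMP} therefore gives
\begin{equation}\label{E:HARDY}
\|f\|_a\lesssim\|f\|_{a+2}+\|\nabla f\|_{a+2},\qquad a\ge0 .
\end{equation}
Functions smooth on $\overline\Omega$ are dense in all the spaces with nonnegative weight exponents that we use. To see this, replace $f$ by $f(\tau x)$ with $\tau<1$ and mollify.

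\begin{lemma}\label{L:WEIGHTED}
\begin{enumerate}
\item[(a)] We have $\|w^{b/2}\nabla^b\cL^If\|_\infty\lesssim\|f\|_{b+|I|+10,4}$, and the factor $w^{b/2}$ may be omitted if $b\le2$. Consequently, if the operators $D_1,\dots,D_m$ contain $b$ Cartesian derivatives in total, then
\[
\|D_1f_1\cdots D_mf_m\|_{4+b}\lesssim\|f_1\|_{|D_1|,4}\prod_{j\ge2}\|f_j\|_{|D_j|+10,4}.
\]
In particular, $\|\cdot\|_{k,4}$ is an algebra norm for $k\ge20$, up to a constant.
\item[(b)] $\|f\|_{N-1,3}\lesssim\|f\|_3^{1/N}\|f\|_{N,3}^{1-1/N}$.
\item[(c)] For every $\varrho>0$, $\|f\|_{N,3}\le\varrho\|\nabla f\|_{N,4}+C_\varrho\|f\|_3$. The embedding $V\subset L^2(w^3)$ is compact.
\item[(d)] For vector fields and $a\ge0$,
\[
\|\nabla f\|_a\lesssim\|\dv f\|_a+\|\curl f\|_a+\sum_j\|\cL_jf\|_a+\|f\|_a .
\]
\item[(e)] Let $\cK f(x)=\int_\Omega|f(x)-f(z)|\,|x-z|^{-3}w^3(z)\,dz$. For every $\varrho>0$,
\[
\|\cK f\|_3\le\varrho\|\nabla f\|_4+C_\varrho\|f\|_3 .
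\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $g=\nabla^b\cL^If$. The right-hand side controls $\|\nabla^jg\|_{4+b+j}$ for $j\le10$. Iterating \eqref{E:HARDY}, we see that it also controls $\|\nabla^jg\|_a$ whenever $j\le2$ and $a\ge\max(0,b+2j-6)$.

If $b\le2$, this gives $g\in H^2(\Omega)\subset L^\infty$. If $b\ge3$, Sobolev's inequality on the ball of radius $d(x)/2$ about $x$ gives
\[
d(x)^b|g(x)|^2\lesssim\sum_{j\le2}\|\nabla^jg\|_{b-3+2j}^2 .
\]
The product estimate follows by distributing the weight among the factors.

(b) It suffices to prove $\|f\|_{k,3}^2\lesssim\|f\|_{k-1,3}\|f\|_{k+1,3}$ for $k\ge1$. For terms without Cartesian derivatives, use that $\cL_j$ is skew-adjoint in $L^2(w^3)$. For the others, let $g=\nabla^{b-1}\cL^If$ and integrate by parts:
\[
\|\nabla g\|_{3+b}^2\lesssim\|g\|_{2+b}\big(\|\nabla^2g\|_{4+b}+\|\nabla g\|_{2+b}\big).
\]
Then apply \eqref{E:HARDY} to the last term.

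(c) By \eqref{E:HARDY}, $\|f\|_{N,2}\lesssim\|f\|_{N,3}+\|\nabla f\|_{N,4}$. So on bounded sets for the right-hand side, the contribution of a thin boundary layer to $\|f\|_{N,3}$ is uniformly small. Rellich's theorem applies in the interior, and the embedding into $\|\cdot\|_{N,3}$ is compact. Ehrling's lemma gives the inequality. The same argument with $N=0$ gives the statement about $V$.

(d) For $r\ge R/4$, the angular derivatives together with $\dv f$ and $\curl f$ determine $\pa_rf$ pointwise. On the remaining ball, apply the identity $\int|\nabla g|^2=\int(\dv g)^2+\frac12\int|\curl g|^2$ to a cutoff $g$ of $f$.

(e) The region $|x-z|\ge\varrho$ contributes at most $C_\varrho\|f\|_3$. In the remaining region write $z=x+h$ and
\[
|f(x)-f(z)|\le|h|\int_0^1|\nabla f(x+\tau h)|\,d\tau .
\]
Since $d$ is concave, $w(x+\tau h)\gtrsim(1-\tau)w(x)+\tau w(z)$. Considering $\tau\le\frac12$ and $\tau\ge\frac12$ separately, we obtain
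\[
w(x)^{3/2}w(z)^3\lesssim\tau^{-1/2}w(x+\tau h)^2 .
\]
By Minkowski's inequality, this region contributes at most
\[
C\|\nabla f\|_4\int_0^1\tau^{-1/2}d\tau\int_{|h|<\varrho}|h|^{-2}dh\lesssim\varrho\|\nabla f\|_4 .
\]
Rescaling $\varrho$ gives the claim.
\end{proof}

\end{document}
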